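\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\avg}{avg}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Planted Bisection Problem.\\ A Fixed-Temperature Barrier and the Optimality of Simulated Annealing.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the planted bisection model $n$ vertices are split into two hidden halves, and each pair is joined with probability $p$ inside a half and $q<p$ across. In 1993 Jerrum and Sorkin proved that the Metropolis algorithm, which swaps one pair of vertices at a time, finds the halves when $p-q=\Theta(n^{\Delta-2})$ with $\Delta>11/6$. They asked whether annealing works for $3/2<\Delta\le 11/6$, that is, down to the exponent at which recovery becomes impossible.

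We answer this question affirmatively and in a sharp form. From every initial bisection, $O(n^2)$ Metropolis steps followed by greedy descent recover the halves down to the information-theoretic threshold, including its constant. Below that threshold the same procedure attains the optimal error exponent. A single temperature suffices once the signal-to-noise ratio exceeds a constant multiple of $\log n/\log\log n$, which covers every $\Delta>3/2$. For $p+q=1$ and a worst-case start we prove that this order is necessary, whereas annealing needs only $(1+\epsilon)\sqrt{2\log n}$. The proofs adapt the swap-summation argument of Gamarnik and Zadik for sparse regression.
\end{abstract}

\section{Introduction}

We work with the following random graph model. Let $n=2N$, and let $\Omega$ be the set of \emph{bisections}, that is, of vectors $x\in\{\pm1\}^n$ whose entries sum to zero. A bisection $\sigma\in\Omega$ is hidden. We observe a graph $G$ on $[n]$ in which each pair $\{i,j\}$ is independently an edge, with probability $p$ if $\sigma_i=\sigma_j$ and with probability $q$ otherwise. The parameters $0\le q<p\le1$ may depend on $n$. The task is to infer $\sigma$, up to sign, from $G$.

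The model is a classical test case for minimum bisection heuristics \cite{BCLS,Bop}, and in statistics it is the basic stochastic block model. The maximum likelihood estimator minimizes $\cut(x)$, the number of edges between the two sides of $x$. Minimum bisection is also one of the first problems on which simulated annealing was evaluated \cite{KGV,JAMS}.

Two notions of recovery concern us. \emph{Exact recovery} asks for $\pm\sigma$ with high probability (w.h.p.). \emph{Approximate recovery} asks that $\err(x)$, the fraction of misplaced vertices under the better of the two signs, be small. Set
\[
\rho=\frac{p+q}2,\quad \gamma=\frac{p-q}2,\quad d=n\rho(1-\rho),\quad \lambda=\frac{n\gamma}{\sqrt d},\quad
I=N\Big(\sqrt{p(1-q)}-\sqrt{q(1-p)}\Big)^2 .
\]
We call $\lambda$ the signal-to-noise ratio; $I$ is of order $\lambda^2$. The information-theoretic limits are known. Exact recovery is possible when $I\ge(1+\epsilon)\log n$ and impossible when $I\le(1-\epsilon)\log n$, by work of Abbe, Bandeira and Hall \cite{ABH} and of Mossel, Neeman and Sly \cite{MNS}. For $1\ll I\ll n$, Zhang and Zhou \cite{ZZ} showed that the minimax error is $\exp(-(1+o(1))I)$. Refined spectral methods and semidefinite programming reach the exact recovery threshold in polynomial time \cite{MNS,HWX}.

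Much less is known about annealing. Answering a question of Boppana and Bui, Jerrum and Sorkin \cite{JS} proved that the Metropolis algorithm at a suitable fixed temperature finds $\sigma$ in $O(n^{2+\epsilon})$ steps if $p-q=\Theta(n^{\Delta-2})$ with $\Delta>11/6$. They left open whether annealing is effective for $3/2<\Delta\le11/6$. Carson and Impagliazzo \cite{CI} reached $\Delta>7/4$ for randomized hill-climbing, the zero-temperature case, and $p-q=\Omega(n^{-1/2}\log^3n)$ for a specially designed hill-climbing procedure. A positive answer cannot be inferred from the existence of other efficient algorithms. For planted cliques, the Metropolis process fails far inside the range where the problem is easy \cite{Jer,CMZ}.

The closest recent work is that of Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW}. They show that single-site Glauber dynamics reaches a nontrivial correlation with the signal in polynomial time, in spiked matrix models and in the sparse block model, when $\lambda$ is a large constant. Rajaraman and Wu \cite{RW} relate such dynamics to approximate message passing. These analyses rely on rapid mixing of the model with the signal removed, which confines them to high temperature, and they concern correlation and not exact recovery. Zhuo and Gao \cite{ZG} analyze a Metropolis--Hastings sampler in the exact recovery regime, starting from an accurate initial estimate. To our knowledge, the question of Jerrum and Sorkin has remained open, and no annealing algorithm was known to reach the threshold $I=\log n$ without such an estimate.

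Our approach comes from sparse linear regression. Gamarnik and Zadik \cite{GZ} take a point that no swap improves, and add up the corresponding inequalities over all swaps of a wrong coordinate for a right one. The sum is a quadratic form in which a uniform bound on the random matrix makes the signal dominate the noise. It follows that there are no spurious local minima and that local search succeeds from every start. For bisections this conclusion is false, because there are deep local minima nearly orthogonal to $\sigma$. We show that the argument still applies away from those points, and that a second summation, over \emph{pairs} of swaps, rules out trapping near them at a suitable positive temperature.

\section*{Results}

We prove two sets of results about the swap chain of \cite{JS}.

(a) The first is a barrier at fixed temperature. If $p+q=1$ and $1\le\lambda\le c\log n/\log\log n$, then at every temperature there is a start from which the Metropolis algorithm needs more than $\ee^{\sqrt n}$ steps to find $\pm\sigma$.

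(b) The second set is positive, and holds at all densities and from every start. If $\lambda$ exceeds a constant depending on $\epsilon$, then $O(n^2)$ Metropolis steps followed by greedy descent give
\[
\err\le\exp(-(1-\epsilon)I).
\]
Annealing therefore achieves exact recovery down to the information-theoretic threshold. If $\lambda\ge C\log n/\log\log n$, then the Metropolis algorithm alone finds $\pm\sigma$ in $O(n^2\log n)$ steps. Since $\lambda\ge(p-q)\sqrt n$, either statement settles the question of Jerrum and Sorkin for all $\Delta>3/2$.

For $p+q=1$ we have $I=\lambda^2/2$. So in the range $(1+\epsilon)\sqrt{2\log n}\le\lambda\le c\log n/\log\log n$, cooling is superpolynomially faster than every fixed temperature, when both are judged by their worst start. An earlier separation between the two algorithms, on specially built spanning tree instances, is due to Wegener \cite{Weg}.

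\subsection*{Beyond the Random Graph}

The part of the analysis that produces a constant correlation with $\sigma$ (Corollary \ref{cor:basin}) uses the graph only through two deterministic inequalities, and holds for any graph satisfying them. It needs no mixing estimate, and for large $\lambda$ it allows temperatures that are an arbitrarily small multiple of the noise scale $\sqrt d$. We have not optimized constants and make no claim near $\lambda=1$. We also leave open whether hill-climbing from a uniformly random start succeeds for $3/2<\Delta\le7/4$, and whether such a start can avoid the barrier in (a).

\section*{Notation}

The adjacency matrix of $G$ is $A$, and $\one$ is the all-ones vector. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\avg$ for a uniform average. The edge sets of $G$, inside $S$, and between $S$ and $S'$ are $E$, $E(S)$ and $E(S,S')$. For $x\in\Omega$ put
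\[
m(x)=\frac{\sigma\cdot x}{n},\qquad s(x)=\frac{N(1-m(x))}2 .
\]
Each side of $x$ contains $s(x)$ vertices on which $x$ and $\sigma$ disagree, and $\err(x)=(1-|m(x)|)/2$. Logarithms are natural, and $n$ is assumed large throughout.

\section*{Structure of the Paper}

Section 2 states the theorems and explains the ideas behind them. Section 3 proves the barrier. Section 4 proves the results on local minima and on the success of the algorithms.

\section{Main Results and Proof Ideas}

Define the noise matrix $W$ by $A=\rho\one\one^T+\gamma\sigma\sigma^T+W$. Thus $W_{ij}=A_{ij}-\EE A_{ij}$ for $i\ne j$, and $W_{ii}=-p$. For $x\in\Omega$,
\begin{equation}\label{eq:cut}
\cut(x)=\frac{|E|}2-\frac{x^TAx}4=\frac{|E|}2-\frac{\gamma n^2m(x)^2}4-\frac{x^TWx}4 .
\end{equation}
We will use the relations
\begin{equation}\label{eq:par}
\lambda\le2\sqrt d\le\sqrt n,\qquad \lambda^2/4\le I\le\lambda^2 .
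\end{equation}
The first holds because $\gamma\le\min\{\rho,1-\rho\}\le2\rho(1-\rho)$. For the second put $P=p(1-q)$ and $Q=q(1-p)$. Then $I=2n\gamma^2/(\sqrt P+\sqrt Q)^2$, and $P+Q=2\rho(1-\rho)+2\gamma^2$ lies between $2\rho(1-\rho)$ and $4\rho(1-\rho)$.

A \emph{swap} at $x\in\Omega$ is one of the $N^2$ pairs $e=(i,j)$ with $x_i=1$ and $x_j=-1$. It produces the bisection $x^e$ in which $i$ and $j$ change sides, at the cost $\delta_e(x)=\cut(x^e)-\cut(x)$. A \emph{Metropolis step} at inverse temperature $\beta\ge0$ picks a uniformly random swap and performs it with probability $\min\{1,\ee^{-\beta\delta_e(x)}\}$. This chain is reversible for the probability measure $\mu(x)\propto\ee^{-\beta\cut(x)}$ on $\Omega$. We measure $\beta$ against the signal and against the noise by
\[
h=\beta n\gamma,\qquad b=\beta\sqrt d,\qquad\text{so that } h=b\lambda .
\]

\subsection{Below $\log n/\log\log n$: Failure of the Metropolis Algorithm}

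\begin{theorem}\label{thm:barrier}
There is a constant $c>0$ with the following property. Let $p+q=1$ and $1\le\lambda\le c\log n/\log\log n$. Then w.h.p., for every $\beta\ge0$, there is an initial bisection from which the Metropolis chain visits $\{\sigma,-\sigma\}$ within $\ee^{\sqrt n}$ steps with probability at most $\ee^{-\sqrt n}$.
\end{theorem}

Two requirements conflict here. Unless $h$ is at least of order $\log n$, the measure $\mu$ gives $\sigma$ negligible mass. If $b$ exceeds a large multiple of $\log\log n$, the chain cannot leave certain local minima created by the noise. Both obstacles can be avoided only if $\lambda=h/b$ is at least of order $\log n/\log\log n$.

\subsection{Down to the Threshold: The Absence of Intermediate Local Minima and the Success of Annealing}

\subsection*{The Absence of Intermediate Local Minima}

\begin{definition}
A bisection $x$ is a \textbf{local minimum} if $\delta_e(x)\ge0$ for every swap $e$ at $x$.
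\end{definition}

Every local minimum is either nearly orthogonal to $\sigma$ or as accurate as an estimator can be.

\begin{theorem}\label{thm:local}
For every $\epsilon\in(0,1)$ there is $\lambda_\epsilon$ such that, if $\lambda\ge\lambda_\epsilon$, then w.h.p. every local minimum $x$ satisfies
\[
|m(x)|\le250/\lambda\qquad\text{or}\qquad\err(x)\le\exp(-(1-\epsilon)I).
\]
\end{theorem}

\subsection*{Success of Simulated Annealing}

\noindent\textbf{Simulated Annealing (SA)}
\begin{itemize}
\item[0.] Input: the graph, a bisection $X_0$, and a schedule $\beta_1,\dots,\beta_T$.
\item[1.] For $t=1,\dots,T$, obtain $X_t$ from $X_{t-1}$ by a Metropolis step at $\beta_t$.
\item[2.] Starting from $X_T$, perform swaps of negative cost, in any order, until there are none. Output the resulting bisection $\hat x$.
\end{itemize}
Step 2 performs at most $N^2$ swaps, because the cut is an integer in $[0,N^2]$. From now on $K$ denotes a sufficiently large absolute constant.

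\begin{definition}
An inverse temperature $\beta$ is \textbf{admissible} if $h\ge K\ee^{Kb}$. A schedule of length $T\le\ee^{\sqrt n}$ is \textbf{admissible} if it contains $201n^2$ consecutive steps at one admissible $\beta$, and $\beta_t\ge\beta$ at all later steps.
\end{definition}

If $\lambda\ge2K\ee^K$, then every $\beta$ with $b\in[1/2,1]$ is admissible. In that case the constant schedule $\beta=d^{-1/2}$ of length $201n^2$ is admissible. So is the geometric schedule that spends $201n^2$ steps at each of $\beta=2^j/n$, $j=0,\dots,\lceil\log_2n\rceil$, which requires no knowledge of $p$ and $q$.

\begin{theorem}\label{thm:SA}
For every $\epsilon\in(0,1)$ there is $\lambda_\epsilon$ such that, if $\lambda\ge\lambda_\epsilon$, then w.h.p. the graph has the following property. For every $X_0\in\Omega$ and every admissible schedule, with probability $1-o(1)$ the output of SA satisfies
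\[
\err(\hat x)\le\exp(-(1-\epsilon)I).
\]
In particular, $\hat x=\pm\sigma$ with probability $1-o(1)$ whenever $(1-\epsilon)I\ge\log n$.
\end{theorem}

The next theorem dispenses with Step 2, and shows that the range in Theorem \ref{thm:barrier} is optimal up to the constant.

\begin{theorem}\label{thm:met}
Let $\lambda\ge K^2\log n/\log\log n$ and $\beta=K\log n/(n\gamma)$. Then w.h.p. the graph has the following property. From every $X_0\in\Omega$, the Metropolis chain at $\beta$ visits $\{\sigma,-\sigma\}$ within $33Kn^2\log n$ steps with probability $1-o(1)$.
\end{theorem}

In both theorems the $o(1)$ is uniform over starts and schedules. The main difficulty is the band of bisections with $m(x)$ close to zero. There the noise can overwhelm the drift of $m$, so a sum over single swaps has no definite sign. We ask instead how the drift \emph{changes} when a swap moves $x$ towards $\sigma$. The answer is a sum over pairs of swaps, and its main term is a bilinear form $y^TAz$. The signal contributes a product of two positive numbers to this form at every point of the band, and the contribution of the noise is uniformly small. The band therefore behaves like a saddle, and reversibility turns this into a bound on the time needed to leave it.

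\section{Proof of Theorem \ref{thm:barrier}}

In this section the hypotheses of Theorem \ref{thm:barrier} are in force, so $\rho=1/2$, $d=n/4$ and $\lambda=2\gamma\sqrt n$.

\subsection{Auxiliary Lemmata}

\begin{lemma}\label{lem:hot}
W.h.p., for all $\beta$ with $h\le\frac18\log N$, we have $\mu(\sigma)\le N^{-\lfloor\sqrt N\rfloor/2}$.
\end{lemma}

\begin{proof}
Let $\hat p$ and $\hat q$ be the observed edge densities inside and across the halves of $\sigma$. Their standard deviations are $O(1/n)$ and $2\gamma\ge n^{-1/2}$, so w.h.p. $\hat p-\hat q\le4\gamma$. Put $s=\lfloor\sqrt N\rfloor$. The average of $\cut(x)-\cut(\sigma)$ over the $\binom Ns^2\ge N^s$ bisections with $s(x)=s$ equals $2s(N-s)(\hat p-\hat q)\le4sn\gamma$. Jensen's inequality gives $1/\mu(\sigma)\ge N^s\ee^{-4hs}\ge N^{s/2}$.
\end{proof}

For low temperatures we use a theorem of Minzer, Sah and Sawhney.

\begin{theorem}[\cite{MSS}]\label{thm:MSS}
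There is a constant $c_0>0$ such that w.h.p. the random graph $G(n,1/2)$, $n$ even, has a bisection in which every vertex has at least $c_0\sqrt n$ more neighbors on its own side than on the other.
\end{theorem}

We say that two bisections are at distance $r$ if they differ on exactly $2r$ vertices.

\begin{lemma}\label{lem:cold}
Let $r=\lfloor n/\log^2n\rfloor$. W.h.p. there is $x^*\in\Omega$, at distance more than $r$ from both $\sigma$ and $-\sigma$, such that every $y\in\Omega$ at distance $r$ from $x^*$ has $\cut(y)\ge\cut(x^*)+c_0r\sqrt n/2$.
\end{lemma}

\begin{proof}
By symmetry we may take $\sigma$ uniformly random. Let $A^0$ be the adjacency matrix of an independent $G(n,1/2)$. Independently for each pair, set $A_{ij}=(1+\sigma_i\sigma_j)/2$ with probability $2\gamma$, and $A_{ij}=A^0_{ij}$ otherwise. Then $A$ has the required law. Choose $x^*$, as a function of $A^0$, by Theorem \ref{thm:MSS}. By Chebyshev's inequality $|\sigma\cdot x^*|\le n^{2/3}$ w.h.p., which gives the claim about distances.

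Given such $A^0$ and $\sigma$, the mean of $x^*_i(Ax^*)_i$ is at least $(1-2\gamma)c_0\sqrt n-\gamma(n^{2/3}+2)$. It is a sum of independent terms bounded by $1$, of total variance at most $2\gamma n\le\sqrt n\log n$. By Bernstein's inequality it deviates from its mean by $n^{1/3}$ with probability $o(1/n)$. Hence w.h.p.
\begin{equation}\label{eq:margin}
x_i^*(Ax^*)_i\ge c_0\sqrt n/2\qquad\text{for all }i .
\end{equation}

There are at most $(2n)^{2r}$ vectors $z\in\{0,\pm1\}^n$ with $2r$ nonzero entries. For each of them, Hoeffding's inequality gives $\PP(z^TWz\ge t)\le\exp(-t^2/(4r^2))$ for $t>0$. So w.h.p. $z^TWz\le4r\sqrt{r\log n}$ for all such $z$.

Now write $y=x^*-2z$, where $z$ is the restriction of $x^*$ to the vertices on which $y$ and $x^*$ differ. Since $\one\cdot z=0$, (\ref{eq:cut}) and (\ref{eq:margin}) give
\[
\cut(y)-\cut(x^*)=z^TAx^*-z^TAz\ge c_0r\sqrt n-4\gamma r^2-4r\sqrt{r\log n}.
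\]
The last two terms are $o(r\sqrt n)$.
\end{proof}

\subsection{Proof of the Theorem}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Take $c=c_0/60$ and $T=\ee^{\sqrt n}$, and assume the conclusions of the two lemmas.

\textbf{Case 1:} $h\le\frac18\log N$. The chain started from $\mu$ visits $\pm\sigma$ by time $T$ with probability at most $2(T+1)\mu(\sigma)\le\ee^{-\sqrt n}$. The same bound then holds for some fixed start.

\textbf{Case 2:} $h>\frac18\log N$. Now $\beta\sqrt n=2h/\lambda\ge(\log\log n)/(5c)$. Start at $x^*$. A step changes the distance to $x^*$ by at most one, so before reaching $\pm\sigma$ the chain must visit the set $\Sigma$ of bisections at distance $r$ from $x^*$. We have $|\Sigma|=\binom Nr^2\le\exp(5r\log\log n)$. By stationarity of $\mu$, for every $t$,
\[
\PP_{x^*}(X_t\in\Sigma)\le\frac{\mu(\Sigma)}{\mu(x^*)}\le\exp\Big(5r\log\log n-\frac{\beta c_0r\sqrt n}2\Big)\le\exp(-r\log\log n).
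\]
A union bound over $t\le T$ finishes the proof.
\end{proof}

\section{Simulated Annealing and the Absence of Intermediate Local Minima}

\subsection{Preliminaries}

We use Bernstein's inequality in the following form \cite{Tro}. If $Z_1,Z_2,\dots$ are finitely many independent, centered, symmetric $k\times k$ matrices with $\|Z_l\|\le L$ and $\|\sum_l\EE Z_l^2\|\le v$, then
\begin{equation}\label{eq:bern}
\PP\Big(\Big\|\sum_lZ_l\Big\|\ge t\Big)\le2k\exp\Big(-\frac{t^2}{2v+2Lt/3}\Big).
\end{equation}
Put $\bar A=A-\rho\one\one^T=\gamma\sigma\sigma^T+W$. The next definition takes the place of the restricted isometry property in \cite{GZ}. Its first condition is the cut norm bound used by Gu\'edon and Vershynin \cite{GV}.

\begin{definition}
The graph is \textbf{typical} if $|y^TWz|\le6n\sqrt d\,\|y\|_\infty\|z\|_\infty$ for all $y,z\in\mathbb R^n$, and $\|\bar A\|_F^2\le3nd$.
\end{definition}

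Throughout this section $\lambda\ge2$, so that $d\ge1$ by (\ref{eq:par}).

\begin{lemma}\label{lem:typ}
The graph is typical w.h.p.
\end{lemma}

\begin{proof}
Note that $p(1-p)+q(1-q)=2\rho(1-\rho)-2\gamma^2$. For the first condition it suffices to treat $y,z\in\{\pm1\}^n$. The diagonal contributes at most $n$. The rest is $\sum_{i<j}(y_iz_j+y_jz_i)W_{ij}$, to which (\ref{eq:bern}) applies with $k=1$, $L=2$ and $v=2nd$. It exceeds $5n\sqrt d$ in absolute value with probability at most $2\ee^{-2n}$, and there are $4^n$ pairs $(y,z)$.

The sum $\sum_{i<j}\bar A_{ij}^2$ has independent terms in $[0,1]$ and mean at most $nd/2$. By Chebyshev's inequality it is at most $nd$ w.h.p. The diagonal adds at most $n$ to $\|\bar A\|_F^2$.
\end{proof}

For a swap $e=(i,j)$, let $u_e\in\mathbb R^n$ have entry $1$ at $i$, entry $-1$ at $j$, and zeros elsewhere. Put $\tau_e=-\sigma\cdot u_e/2\in\{-1,0,1\}$. Then, writing $m=m(x)$,
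\[
x^e=x-2u_e,\qquad m(x^e)=m+4\tau_e/n .
\]
A fraction $(1-m)^2/4$ of the swaps at $x$ have $\tau_e=1$, and we call them \emph{correcting}. A fraction $(1+m)^2/4$ have $\tau_e=-1$. From (\ref{eq:cut}),
\begin{equation}\label{eq:cost}
\delta_e(x)=u_e^TAx+2A_{ij}=-2n\gamma m\tau_e+\xi_e,\qquad \xi_e:=(Wx)_i-(Wx)_j+2A_{ij}.
\end{equation}
In a typical graph, at every $x\in\Omega$,
\begin{equation}\label{eq:xi}
\avg_e|\xi_e|\le\|Wx\|_1/N+2\le14\sqrt d .
\end{equation}

\begin{lemma}\label{lem:noisy}
Let the graph be typical and $m=m(x)>0$. Apart from a set containing at most a fraction $14/(\lambda m)$ of all swaps at $x$, swaps with $\tau_e=1$ have $\delta_e(x)\le-n\gamma m$, and swaps with $\tau_e=-1$ have $\delta_e(x)\ge n\gamma m$.
\end{lemma}

\begin{proof}
By (\ref{eq:xi}) and Markov's inequality, at most that fraction of the swaps have $|\xi_e|>n\gamma m$. Apply (\ref{eq:cost}) to the others.
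\end{proof}

Finally we need a standard estimate for exit times. For $\phi:\Omega\to\mathbb R$ let $\|\phi\|_\mu^2=\EE_\mu\phi^2$. The Dirichlet form of the Metropolis chain is
\[
\cE(\phi)=\tfrac12\,\EE_\mu\Big[\avg_e\min\{1,\ee^{-\beta\delta_e(x)}\}\,\big(\phi(x^e)-\phi(x)\big)^2\Big].
\]

\begin{lemma}\label{lem:exit}
Suppose that $\cE(\phi)\ge\theta\|\phi\|_\mu^2$ for all $\phi$ vanishing outside $B\subseteq\Omega$. Then for $x\in B$,
\[
\PP_x(X_0,\dots,X_t\in B)\le\sqrt{\mu(B)/\mu(x)}\;\ee^{-\theta t}.
\]
\end{lemma}

\begin{proof}
Let $M$ be the transition matrix restricted to $B\times B$. It is self-adjoint in $L^2(\mu)$ and has nonnegative entries. So its norm equals its largest eigenvalue, which is at most $1-\theta$. The probability in question is $(M^t\one)(x)$, and $\mu(x)(M^t\one)(x)^2\le\|M^t\one\|_\mu^2\le\ee^{-2\theta t}\mu(B)$.
\end{proof}

\subsection{Key Propositions on the Local Structure of the Cut}

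For an admissible $\beta$ set
\[
\omega=\frac1h+\frac{14}\lambda=\frac{1+14b}h .
\]
Admissibility gives $h\ge K(1+Kb)$, hence $h\ge K$ and $\lambda\ge K^2$. In particular $96\omega\le1/4$. The first proposition says that the chain leaves the uncorrelated band. Its proof is the longest, and we postpone it to Subsection \ref{sec:escape}.

\begin{proposition}\label{prop:escape}
Let the graph be typical and $\beta$ admissible. From every start, with probability at least $1-\ee^{-n}$, the Metropolis chain at $\beta$ reaches a state with $|m|\ge96\omega$ within $200n^2$ steps.
\end{proposition}

The second says that the correlation then grows and persists.

\begin{proposition}\label{prop:drift}
Let the graph be typical and $\beta$ admissible. Suppose that $m(X_0)\ge96\omega$ and that all steps use inverse temperatures at least $\beta$. Then with probability $1-o(1)$ we have $m(X_t)\ge1/4$ for all $n^2\le t\le\ee^{\sqrt n}$.
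\end{proposition}

\begin{proof}
Consider a state with $m\in J:=[48\omega,1/2]$. Let $p_+$ and $p_-$ be the probabilities that the next step raises or lowers $m$. By Lemma \ref{lem:noisy},
\[
p_+\ge\frac1{16}-\frac{14}{\lambda m}\ge\frac1{24},\qquad p_-\le\frac{14}{\lambda m}+\ee^{-hm}\le\frac\omega m\le\frac1{48}.
\]
Put $\Phi_t=(2/3)^{nm(X_t)/4}$. Whenever $m(X_t)\in J$,
\[
\EE[\Phi_{t+1}\mid X_t]=\Big(1-\frac{p_+}3+\frac{p_-}2\Big)\Phi_t\le\Big(1-\frac1{288}\Big)\Phi_t .
\]
So $m$ stays in $J$ for $n^2$ steps with probability at most $(3/2)^{n/8}\ee^{-n^2/288}$. By optional stopping, it leaves $J$ through the lower end with probability at most $(2/3)^{12\omega n}$. This is $o(1)$, since $\omega\ge14/\sqrt n$ by (\ref{eq:par}). Thus $m$ exceeds $1/2$ by time $n^2$ with probability $1-o(1)$.

Each later return to $J$ begins at a value above $1/2-4/n$. By optional stopping again, $m$ then falls below $1/4$ before exceeding $1/2$ with probability at most $(2/3)^{n/16-1}$. There are at most $\ee^{\sqrt n}$ returns, and a union bound completes the proof.
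\end{proof}

Replacing $\sigma$ by $-\sigma$ changes neither the model nor $W$. The two propositions and the strong Markov property therefore give the following.

\begin{corollary}\label{cor:basin}
Let the graph be typical. From any start, run $201n^2$ steps at an admissible $\beta$, and any further steps at inverse temperatures at least $\beta$. With probability $1-o(1)$, uniformly in these choices, $|m(X_t)|\ge1/4$ for all $201n^2\le t\le\ee^{\sqrt n}$.
\end{corollary}

The third proposition is the counterpart of the analysis of local minima in \cite{GZ}.

\begin{proposition}\label{prop:near}
Let $\epsilon\in(0,1)$, $\eta=\epsilon^3/2100$ and $\epsilon I\ge4$. W.h.p. no local minimum $x$ satisfies $\ee^{-(1-\epsilon)I}<s(x)/N\le\eta$.
\end{proposition}

\begin{proof}
Fix $x$ with $s=s(x)$ in this range. Let $S_\pm=\{i:\sigma_i=\pm1,\ x_i\ne\sigma_i\}$ and $S=S_+\cup S_-$. The correcting swaps are the $s^2$ pairs $(i,j)\in S_-\times S_+$. If $x$ is a local minimum, then by (\ref{eq:cost}) each of them satisfies
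\[
x_i(Ax)_i+x_j(Ax)_j+2A_{ij}\ge0 .
\]
Add these inequalities and divide by $s$. Since $x=-\sigma$ on $S$ and $x=\sigma$ elsewhere, the result is $Y\le Z$, where
\[
Y=\sum_{i\in S,\ l\notin S}\sigma_i\sigma_lA_{il},\qquad
Z=2|E(S_+)|+2|E(S_-)|-2\Big(1-\frac1s\Big)|E(S_+,S_-)| .
\]
In terms of four independent binomial variables,
\[
Y=\Bin(2s(N-s),p)-\Bin(2s(N-s),q),\qquad Z=2\Bin(s(s-1),p)-2\Big(1-\frac1s\Big)\Bin(s^2,q).
\]
With $P=p(1-q)$ and $Q=q(1-p)$ as before, let
\[
\psi(t)=(1-p+p\ee^{-t})(1-q+q\ee^t)=1+P(\ee^{-t}-1)+Q(\ee^t-1).
\]
For $t>0$ we have $\EE\ee^{-tY}=\psi(t)^{2s(N-s)}$. Jensen's inequality for the concave power $1-1/s$ gives $\EE\ee^{tZ}\le\psi(-2t)^{s(s-1)}$.

Put $\alpha=\sqrt{Q/P}\in[0,1)$, so that $I/N=P(1-\alpha)^2$. Choose $t$ by $\ee^{-t}=a:=\max\{\alpha,\epsilon/8\}$. Then
\begin{align*}
1-\psi(t)&=P(1-a)(1-\alpha^2/a)\ge P(1-a)(1-\alpha)\ge(1-\epsilon/8)\,I/N,\\
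\psi(-2t)-1&=Pa^{-2}(1-a^2)(1-\alpha^2a^2)\le Pa^{-2}(1-\alpha^2)(1-\alpha^4)\le512\,\epsilon^{-2}I/N .
\end{align*}
Using $s\le\eta N$ and Markov's inequality,
\[
\PP(Y\le Z)\le\exp\Big(-2sI\big[(1-\epsilon/8)(1-\eta)-256\,\eta/\epsilon^2\big]\Big)\le\exp\big(-2sI(1-\epsilon/4)\big).
\]
The number of bisections with $s(x)=s$ is at most $(\ee N/s)^{2s}\le\exp(2s+2s(1-\epsilon)I)$. So the expected number of local minima among them is at most $\exp(2s-\frac32\epsilon Is)\le\ee^{-\epsilon Is}$.

Every $s$ in the range is at least $s_0=\max\{1,N\ee^{-I}\}$, and the sum over these $s$ is at most $2\ee^{-\epsilon Is_0}$. This tends to zero, because either $I\ge\frac12\log N$ or $s_0\ge\sqrt N$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:local}, \ref{thm:SA} and \ref{thm:met}}

By Lemma \ref{lem:typ} we may assume that the graph is typical.

\begin{proof}[Proof of Theorem \ref{thm:local}]
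Let $\eta$ be as in Proposition \ref{prop:near}, and take $\lambda_\epsilon>28/\eta^2$. Then $\epsilon I\ge4$ by (\ref{eq:par}). Let $x$ be a local minimum. So is $-x$, and we may assume $m=m(x)>250/\lambda$. All correcting swaps at $x$ lie in the exceptional set of Lemma \ref{lem:noisy}, hence
\[
m(1-m)^2\le56/\lambda .
\]
This is false for $250/\lambda<m\le1/2$, and also for $1/2\le m\le1-2\eta$. Thus $\err(x)=s(x)/N\le\eta$, and Proposition \ref{prop:near} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SA}]
Apply Corollary \ref{cor:basin} from the beginning of the block of steps at the admissible $\beta$. With probability $1-o(1)$ it gives $|m(X_T)|\ge1/4$. Since $\cut(\hat x)\le\cut(X_T)$, identity (\ref{eq:cut}) and typicality yield
\[
m(\hat x)^2\ge m(X_T)^2-\frac{12}\lambda\ge\frac1{16}-\frac{12}\lambda>\Big(\frac{250}\lambda\Big)^2
\]
when $\lambda_\epsilon$ is large. The output is a local minimum, so Theorem \ref{thm:local} gives the error bound. If $(1-\epsilon)I\ge\log n$, that bound is smaller than $1/N$, which is the least nonzero value of $\err$.
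\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:met}]
Here $h=K\log n$ and $b=h/\lambda\le(\log\log n)/K$, so $\beta$ is admissible. By Corollary \ref{cor:basin}, after possibly replacing $\sigma$ by $-\sigma$, with probability $1-o(1)$
\begin{equation}\label{eq:stay}
m(X_t)\ge1/4\qquad\text{for all }201n^2\le t\le\ee^{\sqrt n}.
\end{equation}
It remains to show that a chain confined to this region finds $\sigma$. We compare each state with much likelier neighbors, in the spirit of \cite{YWJ}.

By (\ref{eq:par}), $d\ge\log n$. Apply (\ref{eq:bern}) with $L=1$ and $v=d$ to the off-diagonal part of $W$, and to each coordinate of its product with $\sigma$. As $\lambda/\sqrt{\log n}\to\infty$, w.h.p.
\begin{equation}\label{eq:op}
\max\{\|W\|,\|W\sigma\|_\infty\}\le5\sqrt{d\log n}\le n\gamma/200 .
\end{equation}

Let $m(x)\ge1/4$, $s=s(x)\ge1$ and $z=x-\sigma$, so that $\|z\|_1=4s$ and $\|z\|_2^2=8s$. By (\ref{eq:op}), at most $s/2$ vertices have $|(Wz)_i|>n\gamma/50$, and all others have $|(Wx)_i|\le n\gamma/40$. By (\ref{eq:cost}), at least $s^2/4$ correcting swaps therefore have
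\[
\delta_e(x)\le-n\gamma/2+n\gamma/20+2\le-n\gamma/3 .
\]
Call these swaps \emph{steep}. Following steep swaps to $\sigma$ gives the upper bound below, and (\ref{eq:cut}) with (\ref{eq:op}) gives the lower bound:
\begin{equation}\label{eq:ratio}
\ee^{-3hs}\le\mu(x)/\mu(\sigma)\le\ee^{-hs/3}.
\end{equation}

For $k\ge1$ let $B_k=\{x:m(x)\ge1/4,\ s(x)\ge k\}$, and let $\phi$ vanish outside $B_k$. Multiply the inequality $\phi(x)^2\le2(\phi(x)-\phi(x^e))^2+2\phi(x^e)^2$ by $\mu(x)/N^2$, and sum over $x\in B_k$ and the steep swaps $e$ at $x$. Steep swaps are always accepted and satisfy $\mu(x)\le\ee^{-h/3}\mu(x^e)$, and each state has $N^2$ neighbors. Hence
\[
\frac{k^2}{4N^2}\|\phi\|_\mu^2\le2\cE(\phi)+2\ee^{-h/3}\|\phi\|_\mu^2 .
\]
Since $\ee^{-h/3}\le1/(16N^2)$, we obtain $\cE(\phi)\ge k^2\|\phi\|_\mu^2/(4n^2)$. Also, by (\ref{eq:ratio}),
\[
\mu(B_k)\le\mu(\sigma)\sum_{s\ge1}(N^2\ee^{-h/3})^s\le\mu(\sigma).
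\]
Now let $x\in B_k$ with $s(x)<2k$. By Lemma \ref{lem:exit} and (\ref{eq:ratio}), the chain started at $x$ stays in $B_k$ for $t_k=\lceil16n^2h/k\rceil$ steps with probability at most $\ee^{3hk-4hk}=\ee^{-hk}$.

Use this from time $201n^2$ on, with $k$ running through the powers of two in $[1,N]$ in decreasing order, and skip a value of $k$ if already $s<k$. On the event (\ref{eq:stay}), leaving $B_k$ means that $s<k$, which is the hypothesis for the next value. After $k=1$ the chain is at $\sigma$. The failure probabilities add up to at most $2\ee^{-h}+o(1)$, and the total time is at most $201n^2+\sum_kt_k\le33Kn^2\log n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:escape}}\label{sec:escape}

We bound the Dirichlet form from below on the band $B=\{x:|m(x)|<96\omega\}$. Escaping a saddle region by an inequality restricted to that region, without any mixing bound, is an idea used for Langevin dynamics by Zhang, Liang and Charikar \cite{ZLC}. Sums over pairs of commuting moves also underlie the discrete Bochner method of \cite{BCDP}.

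Let $\ell(t)=1/(1+\ee^t)$. We will use
\[
\ell(t)\le\min\{1,\ee^{-t}\},\qquad \tfrac14\ee^{-|t|}\le-\ell'(t)=\ell(t)(1-\ell(t))\le\tfrac14,\qquad|\ell''(t)|\le\tfrac14 .
\]
For a swap $e$ at $x$ put $r_e=\ell(\beta\delta_e(x))$ and $w_e=r_e(1-r_e)$. With all averages taken over the swaps at $x$, define
\begin{align*}
U(x)&=\avg_e\tau_er_e, & \kappa(x)&=\avg_e\tau_er_e\big(U(x^e)-U(x)\big),\\
\chi(x)&=\avg_e\tau_e^2w_e, & V(x)&=\avg_e\big(U(x^e)-U(x)\big)^2 .
\end{align*}
Up to the factor $4/n$, the function $U$ is the drift of $m$ when swaps are accepted with the smooth probabilities $r_e$. A positive $\kappa$ means that a move in either direction reinforces the drift in that direction. The first lemma carries out the summation over pairs of swaps.

\begin{lemma}\label{lem:pairs}
In a typical graph, every $x\in\Omega$ satisfies
\[
n\kappa(x)\ge8h\chi(x)^2-24(1+b)^2,\qquad nV(x)\le64(1+b)^2 .
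\]
\end{lemma}

\begin{proof}
For swaps $e,f$ at $x$ put $a_{ef}=u_e^TAu_f=u_e^T\bar Au_f$. This is a signed sum of four entries of $\bar A$, one from each of the four $N\times N$ blocks determined by $x$. Therefore
\begin{equation}\label{eq:aef}
\avg_{e,f}a_{ef}^2\le4\|\bar A\|_F^2/N^2\le48d/n .
\end{equation}
If $f$ shares no vertex with $e$, then $f$ is also a swap at $x^e$, and $\delta_f(x^e)=\delta_f(x)-2a_{ef}$ by (\ref{eq:cost}). At each of $x$ and $x^e$, only $2N-1$ swaps share a vertex with $e$. Setting $g_{ef}=\ell(\beta\delta_f(x)-2\beta a_{ef})-\ell(\beta\delta_f(x))$, we get
\begin{equation}\label{eq:dU}
\big|U(x^e)-U(x)-\avg_f\tau_fg_{ef}\big|\le\frac{2(2N-1)}{N^2}\le\frac8n .
\end{equation}
Taylor's theorem gives $|g_{ef}|\le\beta|a_{ef}|/2$ and $|g_{ef}-2\beta w_fa_{ef}|\le\beta^2a_{ef}^2/2$. The first of these bounds, with (\ref{eq:aef}) and (\ref{eq:dU}), shows that $V(x)\le24b^2/n+128/n^2$. This proves the claim about $V$. The second shows that
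\[
\kappa(x)\ge2\beta\,y^T\bar Az-\frac{24b^2+8}n,\qquad\text{where } y=\avg_e\tau_er_eu_e,\quad z=\avg_f\tau_fw_fu_f .
\]
Split $y^T\bar Az=\gamma(\sigma\cdot y)(\sigma\cdot z)+y^TWz$. Because $\sigma\cdot u_e=-2\tau_e$ and $r_e\ge w_e$,
\[
(\sigma\cdot y)(\sigma\cdot z)=4\big(\avg_e\tau_e^2r_e\big)\big(\avg_f\tau_f^2w_f\big)\ge4\chi(x)^2 .
\]
Each vertex lies in $N$ of the $N^2$ swaps, so $\|y\|_\infty\le1/N$ and $\|z\|_\infty\le1/(4N)$. Typicality gives $|y^TWz|\le6\sqrt d/n$. Altogether $n\kappa(x)\ge8h\chi(x)^2-12b-24b^2-8$.
\end{proof}

The second lemma uses only reversibility.

\begin{lemma}\label{lem:hardy}
For $\phi:\Omega\to\mathbb R$ let $D=\EE_\mu\big[\avg_er_e(\phi(x^e)-\phi(x))^2\big]$. Then $D\le2\cE(\phi)$ and
\[
\EE_\mu[\kappa\phi^2]\le\frac D2+\sqrt{D\;\EE_\mu[V\phi^2]} .
\]
\end{lemma}

\begin{proof}
The first claim follows from $\ell(t)\le\min\{1,\ee^{-t}\}$. Give each pair $(x,e)$, where $e$ is a swap at $x$, the weight
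\[
\frac{\mu(x)r_e}{N^2}=\frac1{N^2}\,\frac{\mu(x)\mu(x^e)}{\mu(x)+\mu(x^e)},
\]
and let $\langle\cdot\rangle$ denote the sum over all pairs with these weights. Inside such a sum we write $\tau$ for $\tau_e$, and $F,F'$ for $F(x),F(x^e)$. In this notation $D=\langle(\phi'-\phi)^2\rangle$.

Reversing a swap preserves its weight, exchanges $F$ with $F'$, and changes the sign of $\tau$. Hence, for every $F:\Omega\to\mathbb R$,
\begin{equation}\label{eq:ibp}
\langle\tau(F'-F)\rangle=-2\langle\tau F\rangle=-2\,\EE_\mu[UF],\qquad\langle F'^2\rangle=\langle F^2\rangle\le\|F\|_\mu^2 .
\end{equation}
Apply the first identity to $F=U\phi^2$, for which
\[
F'-F=(U'-U)\phi\phi'+(U'\phi'+U\phi)(\phi'-\phi).
\]
The Cauchy--Schwarz inequality and the second part of (\ref{eq:ibp}), applied to $U\phi$, give
\[
\langle\tau(U'-U)\phi\phi'\rangle\le-2\|U\phi\|_\mu^2+2\|U\phi\|_\mu\sqrt D\le D/2 .
\]
On the other hand, by Cauchy--Schwarz once more,
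\[
\langle\tau(U'-U)\phi\phi'\rangle=\EE_\mu[\kappa\phi^2]+\langle\tau(U'-U)\phi\,(\phi'-\phi)\rangle\ge\EE_\mu[\kappa\phi^2]-\sqrt{D\;\EE_\mu[V\phi^2]} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
Let $x\in B$. A fraction $(1+m(x)^2)/2\ge1/2$ of the swaps at $x$ have $\tau_e^2=1$. By (\ref{eq:xi}), at least three quarters have $|\xi_e|\le56\sqrt d$. So at least a quarter have both properties, and for those (\ref{eq:cost}) gives
\[
\beta|\delta_e(x)|\le192h\omega+56b=192+2744b .
\]
It follows that $\chi(x)\ge\frac1{16}\ee^{-192-2744b}\ge\ee^{-3000(1+b)}$. Since $h\ge K\ee^{Kb}$ and $K$ is large, $8h\chi(x)^2\ge40\ee^{2b}\ge40(1+b)^2$. Put $\theta=(1+b)^2/n$. Lemma \ref{lem:pairs} now shows that
\[
\kappa\ge16\,\theta\quad\text{and}\quad V\le64\,\theta\qquad\text{on }B .
\]
Let $\phi$ vanish outside $B$, with $\|\phi\|_\mu=1$. Lemma \ref{lem:hardy} gives $16\theta\le D/2+8\sqrt{\theta D}$. As $1+8\sqrt2<16$, this forces $D\ge2\theta$. Hence $\cE(\phi)\ge\theta$.

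For $x,y\in B$, identity (\ref{eq:cut}), typicality and $96\omega\le1$ imply
\[
\beta|\cut(x)-\cut(y)|\le\frac{hn(96\omega)^2}4+3bn\le24(1+14b)n+3bn\le339(1+b)n .
\]
Since $|B|\le2^n$, we have $\mu(B)/\mu(x)\le\ee^{340(1+b)n}$ for all $x\in B$. By Lemma \ref{lem:exit}, the chain stays in $B$ for $200n^2$ steps with probability at most
\[
\exp\big(170(1+b)n-200(1+b)^2n\big)\le\ee^{-n}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABH} E. Abbe, A. S. Bandeira, and G. Hall. Exact recovery in the stochastic block model. \emph{IEEE Transactions on Information Theory}, 62, 2016.

\bibitem{Bop} R. B. Boppana. Eigenvalues and graph bisection: an average-case analysis. In \emph{FOCS}, 1987.

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{Journal of Functional Analysis}, 232, 2006.

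\bibitem{BCLS} T. N. Bui, S. Chaudhuri, F. T. Leighton, and M. Sipser. Graph bisection algorithms with good average case behavior. \emph{Combinatorica}, 7, 1987.

\bibitem{CI} T. Carson and R. Impagliazzo. Hill-climbing finds random planted bisections. In \emph{SODA}, 2001.

\bibitem{CMZ} Z. Chen, E. Mossel, and I. Zadik. Almost-linear planted cliques elude the Metropolis process. \emph{Random Structures \& Algorithms}, 66, 2025.

\bibitem{GZ} D. Gamarnik and I. Zadik. Sparse high-dimensional linear regression. Algorithmic barriers and a local search algorithm. arXiv preprint, 2017.

\bibitem{GV} O. Gu\'edon and R. Vershynin. Community detection in sparse networks via Grothendieck's inequality. \emph{Probability Theory and Related Fields}, 165, 2016.

\bibitem{HWX} B. Hajek, Y. Wu, and J. Xu. Achieving exact cluster recovery threshold via semidefinite programming. \emph{IEEE Transactions on Information Theory}, 62, 2016.

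\bibitem{Jer} M. Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures \& Algorithms}, 3, 1992.

\bibitem{JS} M. Jerrum and G. B. Sorkin. The Metropolis algorithm for graph bisection. \emph{Discrete Applied Mathematics}, 82, 1998. Preliminary version: Simulated annealing for graph bisection, \emph{FOCS}, 1993.

\bibitem{JAMS} D. S. Johnson, C. R. Aragon, L. A. McGeoch, and C. Schevon. Optimization by simulated annealing: an experimental evaluation; Part I, graph partitioning. \emph{Operations Research}, 37, 1989.

\bibitem{KGV} S. Kirkpatrick, C. D. Gelatt, and M. P. Vecchi. Optimization by simulated annealing. \emph{Science}, 220, 1983.

\bibitem{LMRRW} K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman, and D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. In \emph{FOCS}, 2024.

\bibitem{MSS} D. Minzer, A. Sah, and M. Sawhney. On perfectly friendly bisections of random graphs. \emph{Annals of Probability}, 52, 2024.

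\bibitem{MNS} E. Mossel, J. Neeman, and A. Sly. Consistency thresholds for the planted bisection model. \emph{Electronic Journal of Probability}, 21, 2016.

\bibitem{RW} A. Rajaraman and D. X. Wu. Markov chains approximate message passing. arXiv preprint, 2025.

\bibitem{Tro} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics}, 12, 2012.

\bibitem{Weg} I. Wegener. Simulated annealing beats Metropolis in combinatorial optimization. In \emph{ICALP}, 2005.

\bibitem{YWJ} Y. Yang, M. J. Wainwright, and M. I. Jordan. On the computational complexity of high-dimensional Bayesian variable selection. \emph{Annals of Statistics}, 44, 2016.

\bibitem{ZZ} A. Y. Zhang and H. H. Zhou. Minimax rates of community detection in stochastic block models. \emph{Annals of Statistics}, 44, 2016.

\bibitem{ZLC} Y. Zhang, P. Liang, and M. Charikar. A hitting time analysis of stochastic gradient Langevin dynamics. In \emph{COLT}, 2017.

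\bibitem{ZG} B. Zhuo and C. Gao. Mixing time of Metropolis--Hastings for Bayesian community detection. \emph{Journal of Machine Learning Research}, 22, 2021.

\end{thebibliography}

\end{document}
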